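# Many-particle polynomials and long-time tails in non-gradient lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time tails of equilibrium time correlations for speed-change exclusion processes on $\mathbb Z^d$ that are reversible for Bernoulli measures. No gradient or smallness condition is imposed. The autocorrelation of a local observable either decays faster than every power or is asymptotic to a positive multiple of $t^{-nd/2-k}$, with integers $n\ge1$ and $k\ge0$. We compute the multiplicity of each exponent. For inversion-symmetric rates, the integrand of the Green–Kubo formula is $(A+o(1))t^{-d-3}$, and $A$ is positive for generic rates of sufficiently large range. The proof starts from the small algebraic rate of homogenization supplied by subadditive quantities. It amplifies this rate by a bootstrap, in which solutions are approximated on diffusive scales by polynomials in the positions of several particles.

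## 1. Introduction

This paper concerns the rate at which a diffusive lattice gas in equilibrium forgets its initial state. We show that the possible rates are indexed by polynomials in the positions of finitely many particles. The method carries a bootstrap from elliptic homogenization over to configuration space. Its main application is the tail of the current autocorrelation in the Green–Kubo formula.

### 1.1. Motivation and informal summary of results

We study the exclusion process on $\{0,1\}^{\mathbb Z^d}$ with generator
$$Lf=\sum_b c_b\,\pi_bf,\qquad \pi_bf(\eta):=f(\eta^b)-f(\eta). \tag{1.1}$$
The sum runs over nearest-neighbor bonds, and $\eta^b$ is obtained from $\eta$ by exchanging the endpoints of $b$. The rates $c_b$ are local functions for which the Bernoulli measure of density $\rho$ is reversible. Let $P_t=e^{tL}$ and $\chi=\rho(1-\rho)$, and let $j_i=c_{\{0,e_i\}}(\eta_0-\eta_{e_i})$ be the components of the current $j$. The diffusion matrix $D$ is given by the Green–Kubo formula [Sp, Part II, Section 2.2]:
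$$p\cdot Dp=\sum_{i=1}^dp_i^2\,\mathbb E[c_{\{0,e_i\}}]-\frac1\chi\int_0^\infty\langle\!\langle p\cdot j,P_t(p\cdot j)\rangle\!\rangle\,dt. \tag{1.2}$$
Here $\langle\!\langle f,g\rangle\!\rangle$ is the sum of the covariances of $f$ with all translates of $g$. The integrand vanishes identically only for gradient models [Sa]. For the other models, the hydrodynamic limit and the equilibrium fluctuations were obtained in [FUY, F] by the method of Varadhan [V], which gives no rate of decay in (1.2).

Since the simulations of Alder and Wainwright [AW], conservation laws have been expected to produce power-law tails in such correlations. The heuristic is that a microscopic observable acts at late times like a product of density fluctuations and their derivatives; see [MOH, De, MAD]. A product of $n$ densities with $k$ derivatives should have autocorrelation of order $t^{-nd/2-k}$. For the total current, terms that are total derivatives drop out. With one conserved density and inversion symmetry, the first surviving term is cubic in the density gradient, as noted in one dimension in [YWSW]. Power counting then predicts the tail $t^{-d-3}$ in (1.2).

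Rigorous work on relaxation has concentrated on the first exponent, $t^{-d/2}$. It was established for simple exclusion by Bertini and Zegarlinski [BZ] and for zero-range processes by Janvresse, Landim, Quastel and Yau [JLQY]. Cancrini, Cesi and Roberto [CCR] reached it for Kawasaki dynamics up to an arbitrarily small loss. The closest result to ours is due to Gu and Yang [GY]. For (1.1), they computed the coefficient of $t^{-d/2}$ and bounded the remainder by $t^{-(d+\delta)/2}$ for a small $\delta>0$. Additive functionals and quadratic fluctuations of the same model are studied in [GYZ, GZ].

The result of [GY] rests on the quantitative homogenization theorem of Funaki, Gu and Wang [FGW]. That theorem extends the subadditive method of [AS, GGM] to exclusion processes and gives convergence to $D$ at a small, unspecified algebraic rate. We know of no published result that identifies the higher exponents, or the order of the tail in (1.2), for a non-gradient model.

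Our main idea comes from Armstrong, Kuusi and Mourrat [AKM]. They showed, for elliptic equations with random coefficients, that a small algebraic rate can be improved repeatedly once solutions are approximated by polynomials of high degree on large scales. We use polynomials in the positions of $n$ particles, for every $n$. Finitely many of the corresponding moments control $P_tf$ up to an arbitrarily small relative error, and the small rate of homogenization makes these moments almost conserved. Alternating between the two facts raises the decay exponent until a moment with a nonzero limit is met.

The use of moments over dyadic times is also familiar from the asymptotics of parabolic equations [BKL]. We do not treat Gibbs measures with interactions, or several species of particles.

### 1.2. Assumptions

Fix $d\ge1$, $\rho\in(0,1)$, $\Lambda\ge1$ and an integer $\kappa\ge1$. We write $|x|$ for the maximum norm and $B_r:=\{x\in\mathbb Z^d:|x|\le r\}$. Translations act by $\tau_xf(\eta):=f(\eta_{x+\cdot})$. Let $U_b$ be the set of sites within distance $\kappa$ of the bond $b$. The rates satisfy:

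- **(R1)** $\Lambda^{-1}\le c_b\le\Lambda$.
- **(R2)** $c_{b+x}=\tau_xc_b$ for every $x\in\mathbb Z^d$.
- **(R3)** $c_b$ depends only on $(\eta_x)_{x\in U_b\setminus b}$.

Under these conditions $L$ is self-adjoint in $L^2$ of the Bernoulli measure, local functions form a core, and $\Lambda^{-1}I\le D\le\Lambda I$.

### 1.3. Notation

We write $\langle f,g\rangle:=\mathbb E[f\bar g]$ and $\|f\|$ for the $L^2$ norm. For centered functions, $\langle\!\langle f,g\rangle\!\rangle=\sum_x\langle f,\tau_xg\rangle$. Set
$$\mathcal E(f,g):=\frac12\sum_b\langle c_b\pi_bf,\pi_bg\rangle,\qquad \mathcal D(f):=\sum_b\|\pi_bf\|^2.$$
If $u$ is in the domain of $L$ and $\mathcal D(v)<\infty$, then $\langle v,Lu\rangle=-\mathcal E(v,u)$.

Let $\psi_x:=\chi^{-1/2}(\eta_x-\rho)$. The products $\psi_A:=\prod_{x\in A}\psi_x$, over finite sets $A\subseteq\mathbb Z^d$, form an orthonormal basis. We put $\hat f(A):=\langle f,\psi_A\rangle$ and $\operatorname{rad}(A):=\max_{x\in A}|x|$.

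Constants may depend on $(d,\rho,\Lambda,\kappa)$ and on fixed auxiliary data, such as an exponent or a polynomial. They do not depend on the length scales, or on the rates in any other way.

### 1.4. Many-particle polynomials and main results

For $n\ge1$ and $k\ge0$, let $\mathcal P_{n,k}$ be the space of polynomials in $(x_1,\dots,x_n)\in(\mathbb R^d)^n$ that are symmetric in the $n$ points and homogeneous of degree $k$. Define
$$\mathcal P_s:=\bigoplus_{nd/2+k=s}\mathcal P_{n,k}.$$
Let $\mathcal T_s\subseteq\mathcal P_s$ consist of the polynomials that are invariant under a common translation of all the points. These spaces are finite-dimensional, and they are trivial unless $2s$ is an integer.

**Theorem 1.1** (Classification of long-time tails).

(i) *Let $f$ be a centered local function. Either $\langle f,P_tf\rangle$ decays faster than every power of $t$, or there is an $s$ with $\mathcal P_s\ne\{0\}$ such that*
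$$\lim_{t\to\infty}t^s\langle f,P_tf\rangle\quad\text{exists and belongs to }(0,\infty).$$
*For each $\sigma\ge0$, the centered local functions with $\langle f,P_tf\rangle=o(t^{-\sigma})$ form a linear subspace of codimension $\sum_{s\le\sigma}\dim\mathcal P_s$.*

(ii) *The same statements hold with $t^{-d/2}\langle\!\langle f,P_tf\rangle\!\rangle$ in place of $\langle f,P_tf\rangle$ and $\mathcal T_s$ in place of $\mathcal P_s$.*

In particular, every exponent allowed by power counting occurs in every model. The multiplicities depend on neither the rates nor the density.

For the second result, let $\mathcal C_\kappa$ be the set of strictly positive rates that satisfy (R2) and (R3) and are invariant under the inversion $x\mapsto-x$. It is an open convex cone in a finite-dimensional vector space.

**Theorem 1.2** (Tail of the Green–Kubo integrand).

(i) *For every $c\in\mathcal C_\kappa$ there is a nonnegative symmetric matrix $\mathbf A$ such that, for all $p\in\mathbb R^d$,*
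$$\lim_{t\to\infty}t^{d+3}\langle\!\langle p\cdot j,P_t(p\cdot j)\rangle\!\rangle=p\cdot\mathbf Ap.$$

(ii) *There is $\kappa_0(d,\rho)$ such that, for $\kappa\ge\kappa_0$, the matrix $\mathbf A$ is positive definite for all $c$ outside a relatively closed, Lebesgue-null subset of $\mathcal C_\kappa$. The same is true within the subcone of rates invariant under all isometries of $\mathbb Z^d$.*

An exceptional set is necessary, because $\mathbf A=0$ for gradient models.

### 1.5. Outline of the paper

In Section 2 we show that finitely many polynomial moments control a solution on the diffusive scale. In Section 3 we prove that these moments are almost conserved. The only input from homogenization theory is quoted there as Proposition 3.2. Section 4 contains the bootstrap and the proof of Theorem 1.1. Theorem 1.2 is proved in Section 5, by a parity argument and analytic continuation in the rates.

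## 2. Polynomial approximation on diffusive scales

For $R\ge1$, let $X_R$ be the space of centered functions with
$$\|f\|_R^2:=\sum_Ae^{2\operatorname{rad}(A)/R}|\hat f(A)|^2<\infty.$$
The *moment* of $f$ against $w\in\mathcal P_{n,k}$ is
$$M_w(f):=\sum_{\#A=n}w(A)\hat f(A),$$
and we extend this definition linearly in $w$. The Cauchy–Schwarz inequality and the bound $\operatorname{rad}(A)+\operatorname{rad}(A+x)\ge|x|$ give
$$|M_w(f)|\le CR^s\|f\|_R\quad(w\in\mathcal P_s),\qquad|\langle f,\tau_xf\rangle|\le e^{-|x|/R}\|f\|_R^2. \tag{2.1}$$

We prove the two parts of Theorem 1.1 together. In the *local setting*, put
$$\mathcal Q_s:=\mathcal P_s,\qquad N_R(f):=\|f\|_R,\qquad V_R(f):=\|f\|^2.$$
Call a finite sum of functions $\tau_xg-g$, with $g\in X_R$, a *gradient*. In the *extensive setting*, put
$$\mathcal Q_s:=\mathcal T_s,\qquad N_R(f):=\inf_{g\text{ gradient}}\|f+g\|_R,\qquad V_R(f):=R^{-d}\langle\!\langle f,f\rangle\!\rangle.$$
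In the extensive setting we call each $f+g$ a *representative* of $f$. In the local setting the only representative is $f$ itself.

In both settings $N_R$ is nonincreasing in $R$. Neither $V_R$ nor $M_w$, for $w\in\mathcal Q_s$, depends on the representative. Fix a norm on each $\mathcal Q_s$, and let $|a|_s$ be the dual norm of the restriction of a linear functional $a$ to $\mathcal Q_s$. By (2.1),
$$|M(f)|_s\le CR^sN_R(f),\qquad V_R(f)\le CN_R(f)^2. \tag{2.2}$$

The following estimate plays the part of the higher regularity theorem of [AKM], in dual form.

**Proposition 2.1.** *For every $\varepsilon>0$ there is $m<\infty$ such that, for all $R\ge m$ and $f\in X_R$,*
$$N_{2R}(P_{3R^2}f)\le\varepsilon N_R(f)+m\sum_{s\le m}R^{-s}|M(P_{3R^2}f)|_s.$$

The first ingredient is a version of the spatial cutoff estimate of [JLQY]. We allow complex rates for use in Section 5. In that case $P_t$ is the semigroup of the sectorial form $\mathcal E$.

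**Lemma 2.2.** *Suppose the rates satisfy (R2), (R3), $\operatorname{Re}c_b\ge\Lambda^{-1}$ and $|c_b|\le\Lambda$. Then, for $R\ge1$ and $t\ge0$,*
$$\|P_tf\|_R\le e^{Ct/R^2}\|f\|_R.$$

*Proof.* Fix $K\in\mathbb N$ and set $\omega_k:=e^{2\min(k,K)/R}$. Let $\Pi_k$ be conditional expectation given the sites of $B_k$. The operator
$$W:=I+\sum_{k\ge0}(\omega_{k+1}-\omega_k)(I-\Pi_k)$$
multiplies $\psi_A$ by $\omega_{\operatorname{rad}(A)}$. For $u=P_tf$,
$$-\frac d{dt}\langle Wu,u\rangle=\sum_b\operatorname{Re}\langle c_b\pi_bu,\pi_bWu\rangle.$$

Fix $b$ and let $k_b:=\min_{x\in U_b}|x|$. For $k<k_b$ we have $\pi_b\Pi_ku=0$. These terms of $W$, together with the identity, therefore contribute at least $\Lambda^{-1}\omega_{k_b}\|\pi_bu\|^2$.

For $k\ge k_b$, let $\Pi_{k,b}$ be conditional expectation given $B_k\cup U_b$, and write
$$(I-\Pi_k)u=(I-\Pi_{k,b})u+v_{k,b}.$$
The projection $\Pi_{k,b}$ commutes with $\pi_b$ and with multiplication by $c_b$, so the first piece contributes a nonnegative amount. The function $v_{k,b}$ vanishes unless $k\le k_b+2\kappa+1$, and in that range $\omega_{k+1}-\omega_k\le C\omega_{k_b}/R$. Young's inequality now gives
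$$\frac d{dt}\langle Wu,u\rangle\le\frac C{R^2}\sum_b\sum_{k\ge k_b}\omega_{k_b}\|v_{k,b}\|^2.$$

The coefficient $\hat u(A)$ occurs in $v_{k,b}$ only if $U_b$ contains every point of $A$ of maximal norm. This happens for at most $C$ pairs $(k,b)$, and then $k_b\le\operatorname{rad}(A)$. The right side is thus at most $CR^{-2}\langle Wu,u\rangle$. Apply Gronwall's lemma and let $K\to\infty$. ∎

We return to real rates. Since $P_t$ commutes with translations, Lemma 2.2 and the spectral theorem imply
$$N_R(P_tf)\le e^{Ct/R^2}N_R(f),\qquad\|P_{3R^2}f\|_R+R\,\mathcal D(P_{3R^2}f)^{1/2}\le C\|f\|_R. \tag{2.3}$$

We need two elementary inequalities. Let $\pi_{x,y}$ be the difference operator for the exchange of two arbitrary sites. Writing this exchange as a product of nearest-neighbor exchanges along a shortest path, we get
$$\sum_x\|\pi_{x,x+z}g\|^2\le C|z|^2\mathcal D(g). \tag{2.4}$$
Next, let $K\ge1$ be an integer and $z=3Ke_1$. For $x\in A\subseteq B_K$, let $A'$ be the set obtained by moving $x$ to $x+z$. Then
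$$|\hat g(A)|^2\le2|\widehat{\pi_{x,x+z}g}(A)|^2+2|\hat g(A')|^2.$$
The map $(A,x)\mapsto A'$ is injective. Summing, we obtain
$$\sum_{A\subseteq B_K}\#A\,|\hat g(A)|^2\le CK^2\mathcal D(g)+2\sum_{A\not\subseteq B_K}|\hat g(A)|^2. \tag{2.5}$$

The second ingredient is a compactness statement, which does not involve the rates.

**Lemma 2.3.** *Let $R_m\to\infty$, and let $g_m$ be real functions with*
$$\|g_m\|_{R_m}+R_m\mathcal D(g_m)^{1/2}\le C.$$
*Suppose that $R_m^{-s}M_w(g_m)\to\mathfrak m(w)$ for every $s$ and every $w\in\mathcal Q_s$. Then $V_{R_m}(g_m)$ converges. The limit depends only on $\mathfrak m$, and it is zero if and only if $\mathfrak m=0$.*

*Proof.* We omit the index $m$. Set $\gamma^n(x_1,\dots,x_n):=\hat g(\{x_1,\dots,x_n\})$ if the points are distinct, and $\gamma^n:=0$ otherwise. Define
$$G^n(y):=(n!)^{-1/2}R^{nd/2}\gamma^n(\lfloor Ry\rfloor).$$
The map $g\mapsto G=(G^n)_{n\ge1}$ is an isometry into $\bigoplus_nL^2(\mathbb R^{nd})$.

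*Step 1. The sequence $G$ is precompact.* The weighted bound gives uniform exponential tails in $y$. By (2.5),
$$\sum_{\#A>N}|\hat g(A)|^2\le C(K^2/N+e^{-2K})\quad\text{for all }K\ge1.$$
It therefore suffices to treat one fixed $n$.

Let $T_z$ translate the first variable by $z$. We distinguish whether the original and translated tuples both have distinct entries. By (2.4),
$$\|T_z\gamma^n-\gamma^n\|_{\ell^2}^2\le C|z|^2\mathcal D(g)+\sum_x|\gamma^n(x)|^2\,\#\{i\ge2:x_i-x_1=\pm z\}.$$
The average of the right side over $z\in B_{2\delta R}$ is at most $C(\delta^2+(\delta R)^{-d})$. For $|z|\le\delta R$, we average the inequality
$$\|T_z\gamma^n-\gamma^n\|\le\|T_{z+z'}\gamma^n-\gamma^n\|+\|T_{z'}\gamma^n-\gamma^n\|$$
over $z'\in B_{\delta R}$. This shows that the same bound holds for each such $z$. By symmetry it holds in every variable, and the Kolmogorov–Riesz theorem gives precompactness.

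*Step 2. Identification of the limit.* Let $G$ now denote a subsequential limit. Its components are symmetric and have exponential tails. For $w\in\mathcal Q_s$ in $n$ variables,
$$\mathfrak m(w)=(n!)^{-1/2}\int wG^n.$$
In the local setting, $V_R(g)\to\sum_n\|G^n\|^2$ along the subsequence. In the extensive setting, (2.1) and dominated convergence give
$$V_R(g)\to\sum_n\|\bar G^n\|^2,\qquad\bar G^n(y_2,\dots,y_n):=\int_{\mathbb R^d}G^n(z,z+y_2,\dots,z+y_n)\,dz.$$

The functions $G^n$ and $\bar G^n$ have exponential moments, so they are determined by their integrals against polynomials. After symmetrization, these integrals are exactly the values of $\mathfrak m$, up to the factor $(n!)^{1/2}$, in the local and extensive settings respectively. All the claims follow. ∎

*Proof of Proposition 2.1.* We first show that, for $K\ge1$,
$$N_{2R}(g)^2\le C_KV_R(g)+e^{-K}\|g\|_R^2. \tag{2.6}$$
In the local setting, split the sum defining $\|g\|_{2R}^2$ at $\operatorname{rad}(A)=KR$.

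In the extensive setting, note that
$$\langle\!\langle g,g\rangle\!\rangle=\sum_{[A]}\Big|\sum_x\hat g(A+x)\Big|^2,$$
where $[A]$ runs over translation classes. For each of the finitely many classes containing a set $A\subseteq B_{KR}$, spread the total $\sum_x\hat g(A+x)$ equally over the sets $A+x$ with $x\in B_R$. The change is a limit of gradients. The modified classes contribute at most $e^{K+1}V_R(g)$, and the other classes contribute at most $e^{-K}\|g\|_R^2$. This proves (2.6).

Suppose the proposition fails for some $\varepsilon$. Then for each $m$ there is a counterexample $f_m$ at a scale $R_m\ge m$, with rates that may depend on $m$. By (2.3), we may normalize $N_{R_m}(f_m)=1$ and choose a representative with $\|f_m\|_{R_m}\le2$. The functions $g_m:=P_{3R_m^2}f_m$ then satisfy the assumptions of Lemma 2.3 with $\mathfrak m=0$. Hence $V_{R_m}(g_m)\to0$, and (2.6) gives $N_{2R_m}(g_m)\to0$. This contradicts $N_{2R_m}(g_m)>\varepsilon$. ∎

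## 3. Subadditive quantities and almost conserved moments

On functions of $n$ points, let $\bar\Delta:=\sum_{i=1}^n\nabla_{x_i}\cdot D\nabla_{x_i}$. This operator maps $\mathcal Q_s$ to $\mathcal Q_{s-2}$. On polynomials, $e^{t\bar\Delta}$ is a finite series and makes sense for every real $t$. The goal of this section is the following estimate.

**Proposition 3.1.** *There is $\alpha>0$ such that, for every $s$ and $w\in\mathcal P_s$, there is $C$ with*
$$|M_w(P_tf)-M_{e^{t\bar\Delta}w}(f)|\le CR^{s-\alpha}\|f\|_R$$
*for all $R\ge1$, $f\in X_R$ and $0\le t\le4R^2$.*

### 3.1. The duality gap

Let $\ell$ be a power of $3$ and $\square:=\{x\in\mathbb Z^d:|x|<\ell/2\}$. Let $\square^*$ be the set of bonds $\{x,x+e_i\}$ with $x\in\square$. Let $\square^-$ be the set of sites of $\square$ whose neighbors all lie in $\square$. The formal sum $Y_p:=\sum_x(p\cdot x)\psi_x$ has the well-defined differences
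$$\pi_{\{x,x+e_i\}}Y_p=p_i(\psi_x-\psi_{x+e_i}).$$
The two dual quantities are
$$\nu(\square,p):=\inf_\phi\frac1{4\ell^d}\sum_{b\in\square^*}\mathbb E\big[c_b(\pi_bY_p+\pi_b\phi)^2\big],$$
$$\nu^*(\square,q):=\sup_u\frac1{4\ell^d}\sum_{b\in\square^*}\mathbb E\big[2\,\pi_bY_q\,\pi_bu-c_b(\pi_bu)^2\big].$$
Here $\phi$ depends only on the sites of $\square^-$, and $u$ is an arbitrary local function.

**Proposition 3.2** ([FGW, Sections 4 and 5]). *There are $\gamma>0$ and $C<\infty$, depending only on $(d,\Lambda,\kappa)$, such that*
$$J(\square,p):=\nu(\square,p)+\nu^*(\square,Dp)-p\cdot Dp\le C|p|^2\ell^{-\gamma}.$$

In [FGW] the rates are normalized to be at least $1$, which amounts to a change of the time unit.

Let $\phi_p$ be the centered minimizer for $\nu(\square,p)$. It is linear in $p$. Comparison with $\phi=0$ and (2.5) give
$$\|\phi_p\|\le C\ell^{1+d/2}|p|. \tag{3.1}$$
As in [AKM, Section 3] and [FGW], the gap controls the flux of this minimizer.

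**Lemma 3.3.** *For every $u\in L^2$,*
$$\Big|\sum_{b\in\square^*}\langle c_b\pi_b(Y_p+\phi_p)-\pi_bY_{Dp},\pi_bu\rangle\Big|\le C\ell^{(d-\gamma)/2}|p|\Big(\sum_{b\in\square^*}\|\pi_bu\|^2\Big)^{1/2}.$$

*Proof.* The sum $\sum_{b\in\square^*}\pi_bY_q$ telescopes to a combination of the $\psi_x$ with $x\notin\square^-$. Hence $\sum_{b\in\square^*}\langle\pi_bY_q,\pi_b\phi_p\rangle=0$.

Let $u$ be real and local, and let $\Sigma$ be the sum to be estimated. Testing $\nu^*(\square,Dp)$ with $Y_p+\phi_p+\lambda u$ gives, for all $\lambda\in\mathbb R$,
$$-2\lambda\Sigma-\lambda^2\sum_{b\in\square^*}\mathbb E[c_b(\pi_bu)^2]\le4\ell^dJ(\square,p).$$
Optimize in $\lambda$ and apply Proposition 3.2. The general case follows by density. ∎

By linearity, the lemma also holds for complex $p$ and $u$.

### 3.2. Homogenization of local equilibria

For $h\in\ell^2(\mathbb Z^d;\mathbb C)$, set
$$\mathbf e(h):=\prod_x(1+h(x)\psi_x).$$
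For small real $h$ this is the density of an inhomogeneous Bernoulli measure. It is also a generating function for observables of any number of particles. The next lemma is a two-scale expansion for this function; compare [FUY], and [GY] for linear statistics.

**Lemma 3.4.** *There is $\theta>0$ with the following property. Let $g\in C_c^\infty(\mathbb R^d;\mathbb C)$, $S\ge1$ and $h_t:=e^{t\bar\Delta}[S^{-d/2}g(\cdot/S)]$. Then*
$$\|P_t\mathbf e(h_0)-\mathbf e(h_t)\|\le CS^{-\theta}\qquad(0\le t\le S^2).$$
*The constant is uniform for $g$ in bounded subsets of $C_c^\infty$.*

*Proof.* We may take $S$ large. Put $\omega(x):=S^{-d/2}(1+|x|/S)^{-d}$. Then
$$|\nabla^kh_t|\le C_kS^{-k}\omega,\qquad\sum_x\omega(x)^2\le C,\qquad\omega\le S^{-1/2}.$$
Choose a power $\ell$ of $3$ comparable to $S^{1/(4d+4)}$, with $\ell>\kappa+1$. Set $\delta:=\ell^{d+1}S^{-1/2}+\ell^{-\gamma/2}$, which is bounded by a negative power of $S$. Error terms for random variables are measured in $L^2$.

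*Step 1. The ansatz.* Consider any partition of $\mathbb Z^d$ into finite blocks $Q$. Let $\phi=(\phi_Q)$ be a square-summable family of centered functions, with $\phi_Q$ depending only on the sites of $Q$. Define
$$F(h,\phi):=\prod_Q\big(\mathbf e(h\mathbf 1_Q)+\phi_Q\big).$$
The factors are independent and have mean one. Therefore
$$\|F(h,\phi)\|^2\le\exp\Big(2e^{\|h\|_{\ell^2}^2}+2\|\phi\|^2\Big),\qquad\|\phi\|^2:=\sum_Q\|\phi_Q\|^2.$$
Thus $F$ is an entire map into $L^2$. By Cauchy's estimates, its first two derivatives are bounded on bounded sets, uniformly in the partition.

Take the blocks $z+\square$ with $z\in\ell\mathbb Z^d$. Set $p_z:=\nabla h_t(z)$, $\phi_z:=\tau_z\phi_{p_z}$ and $\tilde{\mathbf e}_t:=F(h_t,\phi)$. By (3.1), $\|\phi\|+S^2\|\partial_t\phi\|\le C\ell/S$. Also $\|\partial_th\|_{\ell^2}\le CS^{-2}$. Hence
$$\|\tilde{\mathbf e}-\mathbf e(h)\|+S^2\|\partial_t(\tilde{\mathbf e}-\mathbf e(h))\|\le C\delta. \tag{3.2}$$

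*Step 2. The gradient of the ansatz.* Fix $z$. Let $U$ be the union of the $3^d$ blocks equal or adjacent to $z+\square$. Factor $\tilde{\mathbf e}=\mathbf e_z^{\rm in}\mathbf e_z^{\rm out}$ into the blocks inside and outside $U$. Taylor's formula for $F$ at the point $(h(z)\mathbf 1_U,0)$ gives
$$\mathbf e_z^{\rm in}=\mathbf e(h(z)\mathbf 1_U)+\sum_{x\in U}(h(x)-h(z))\psi_x+\sum_{z'\in U\cap\ell\mathbb Z^d}\phi_{z'}+O\big(\ell^{d+1}S^{-1}\omega(z)^2\big).$$
Here we replaced the derivative of $F$ at that point by its derivative at the origin, at a cost included in the remainder.

For $b\in z+\square^*$, the operator $\pi_b$ annihilates the first term and every $\phi_{z'}$ with $z'\ne z$. By independence,
$$\pi_b\tilde{\mathbf e}=\mathbf e_z^{\rm out}\,\pi_b(Y_{p_z}+\phi_z)+O(\delta S^{-1}\omega(z)). \tag{3.3}$$
In particular, $\mathcal D(\tilde{\mathbf e})<\infty$.

*Step 3. Replacement of the flux.* Let $u$ be real with $\mathcal D(u)<\infty$. Let $u_z$ be the conditional expectation of $\overline{\mathbf e_z^{\rm out}}\,u$ given the sites of $U$. For $b\in z+\square^*$ we have $U_b\subseteq U$ and $\|\pi_bu_z\|\le C\|\pi_bu\|$. Insert (3.3) in $\mathcal E(\tilde{\mathbf e},u)$, apply Lemma 3.3 to each $u_z$, and sum using the Cauchy–Schwarz inequality. This gives
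$$\mathcal E(\tilde{\mathbf e},u)=\frac12\sum_z\sum_{b\in z+\square^*}\langle\mathbf e_z^{\rm out}\pi_bY_{Dp_z},\pi_bu\rangle+O\big(\delta S^{-1}\mathcal D(u)^{1/2}\big).$$

Write $b=\{x,y\}$ with $y=x+e_i$, and set $q:=D\nabla h$ and $\mathbf e_b:=\mathbf e(h\mathbf 1_{b^c})$. By Step 1, $\|\mathbf e_z^{\rm out}-\mathbf e_b\|\le C\delta$. Also $|Dp_z-q(x)|\le C\ell S^{-2}\omega(z)$. We may thus replace $\mathbf e_z^{\rm out}$ by $\mathbf e_b$, and $Dp_z$ by $q(x)$, within the same error. The function $(\psi_x-\psi_y)\mathbf e_b$ is odd under the exchange of $x$ and $y$. It follows that
$$\mathcal E(\tilde{\mathbf e},u)=\Big\langle\sum_{x,i}q_i(x)(\psi_y-\psi_x)\mathbf e_b,\,u\Big\rangle+O\big(\delta S^{-1}\mathcal D(u)^{1/2}\big). \tag{3.4}$$

*Step 4. The heat equation.* Let $E_x:=\partial\mathbf e(h)/\partial h(x)$. Direct computation gives
$$(\psi_y-\psi_x)\mathbf e_b=E_y-E_x-(h(x)-h(y))\psi_x\psi_y\mathbf e_b.$$
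The derivative bounds of Step 1 imply
$$\Big\|\sum_xa_xE_x\Big\|\le C\|a\|_{\ell^2},\qquad\Big\|\sum_ba_b\psi_x\psi_y\mathbf e_b\Big\|\le C\|a\|_{\ell^2}.$$
For the second bound, split the bonds into $2d$ families of disjoint bonds and use each family as a partition.

The coefficients $q_i(x)(h(x)-h(y))$ have $\ell^2$ norm at most $CS^{-5/2}$. Moreover,
$$\sum_i\big(q_i(x)-q_i(x-e_i)\big)=\partial_th(x)+O(S^{-3}\omega(x)).$$
After summation by parts, the sum in (3.4) is therefore $-\partial_t\mathbf e(h)+O(S^{-5/2})$. Together with (3.2), this proves
$$|\langle\partial_t\tilde{\mathbf e},u\rangle+\mathcal E(\tilde{\mathbf e},u)|\le C\delta\big(S^{-2}\|u\|+S^{-1}\mathcal D(u)^{1/2}\big).$$

Apply this at time $t'$ with $u=P_{t-t'}v$, where $v$ is real and local. The left side is then the modulus of $\frac d{dt'}\langle\tilde{\mathbf e}_{t'},P_{t-t'}v\rangle$. Since $\int_0^\infty\mathcal D(P_{t'}v)\,dt'\le C\|v\|^2$, integration over $[0,t]$ gives $\|\tilde{\mathbf e}_t-P_t\tilde{\mathbf e}_0\|\le C\delta$. We conclude by (3.2). ∎

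### 3.3. Proof of Proposition 3.1

By linearity, we may assume that $w$ is the sum, over all permutations of the variables, of a product of monomials $w_1(x_1)\cdots w_n(x_n)$. Define
$$I(h_1,\dots,h_n):=\sum_{x_1,\dots,x_n\text{ distinct}}\ \prod_{i=1}^nh_i(x_i)\psi_{x_i}.$$
This is the coefficient of $\lambda_1\cdots\lambda_n$ in $\mathbf e(\sum_i\lambda_ih_i)$.

Take $\zeta\in C_c^\infty$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{|x|\le2\}$. Set
$$S:=2R^{1+\theta/(2s)},\qquad I_t:=I\big(e^{t\bar\Delta}[w_1\zeta(\cdot/S)],\dots,e^{t\bar\Delta}[w_n\zeta(\cdot/S)]\big).$$
Lemma 3.4, Cauchy's formula on $|\lambda_i|=1$, and homogeneity give
$$\|P_tI_0-I_t\|\le CS^{s-\theta}\le CR^{s-\theta/2}.$$

It remains to remove the cutoff. For $t\le4R^2$ and $|x|\le S$, the cutoff changes $e^{t\bar\Delta}w_i(x)$ by at most $CS^Ce^{-cS^2/R^2}$. Everywhere, both versions are bounded by $C(R+|x|)^{\deg w_i}$. Using the exponential weight on the sets with $\operatorname{rad}(A)>S$, we obtain
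$$|\langle I_t,g\rangle-M_{e^{t\bar\Delta}w}(g)|\le CS^Ce^{-cS/R}\|g\|_R$$
for real $g\in X_R$. The prefactor decays faster than every power of $R$.

Use this at time $t$ with $g=f$, and at time $0$ with $g=P_tf$. The symmetry of $P_t$ and Lemma 2.2 give the proposition with $\alpha=\theta/2$. ∎

## 4. The bootstrap argument

We work in either of the two settings. For $f\in X_R$ and $w\in\mathcal Q_s$, define the corrected moments
$$a_t(w):=M_{e^{-t\bar\Delta}w}(P_tf).$$
The ordinary moments are recovered from the finite sum
$$M_w(P_tf)=\sum_{i\ge0}\frac{t^i}{i!}a_t(\bar\Delta^iw). \tag{4.1}$$
We say that $f$ has *order at least $\sigma$* if $a_t(w)\to0$ as $t\to\infty$ for all $w\in\mathcal Q_s$ with $s<\sigma$. This is a linear condition on $f$.

**Proposition 4.1.** *For each $\sigma\ge0$ there is $C$ with the following property. If $R\ge1$ and $f\in X_R$ has order at least $\sigma$, then*
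$$N_r(P_{r^2}f)\le C(R/r)^\sigma N_R(f)\qquad(r\ge R). \tag{4.2}$$
*For $s\le\sigma$, the limit $a_\infty:=\lim_{t\to\infty}a_t$ exists on $\mathcal Q_s$, and*
$$|a_{r^2}-a_\infty|_s\le Cr^{s-\alpha}(R/r)^\sigma N_R(f),\qquad|M(f)-a_\infty|_s\le CR^{s-\alpha}N_R(f). \tag{4.3}$$

### 4.1. Rough sketch of the argument

Suppose (4.2) is known with an exponent $\beta<\sigma$. By Proposition 3.1, the moments then drift more slowly than this bound suggests, by a factor $r^{-\alpha}$. A moment with small $s$ tends to zero, so it is no larger than its remaining drift. A moment with large $s$ is suppressed by its normalization $r^{-s}$. All normalized moments thus gain a fixed power of $r$, and Proposition 2.1 passes this gain to the solution.

In [AKM], a boundary layer eventually halts the iteration. Here the iteration takes place in the whole space, and the gain never degenerates.

### 4.2. Improving the exponent

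*Proof of Proposition 4.1.* By homogeneity, assume $N_R(f)\le1$. Set $N(r):=N_r(P_{r^2}f)$ and $r_k:=2^kR$. By (2.3), $N(r)\le C$ for all $r\ge R$, and $N(r')\le CN(r)$ for $r\le r'\le2r$.

Let $r^2\le t\le4r^2$. Apply Proposition 3.1, over a time $t-r^2$, to representatives of $P_{r^2}f$ and to the homogeneous components of $e^{-t\bar\Delta}w$. This yields
$$|a_t-a_{r^2}|_s\le Cr^{s-\alpha}N(r). \tag{4.4}$$
In the same way, $|a_{R^2}-M(f)|_s\le CR^{s-\alpha}$. In particular, $|a_{R^2}|_s\le CR^s$.

Let $\mathcal S(\beta)$ be the statement that $N(r_k)\le C2^{-k\beta}$ for all $k$, with $C$ independent of $f$ and $R$. We already know $\mathcal S(0)$. We claim that
$$\mathcal S(\beta)\implies\mathcal S(\beta'),\qquad\beta':=\min(\beta+\alpha/2,\sigma). \tag{4.5}$$

*Step 1. Improvement of the moments.* By $\mathcal S(\beta)$ and (4.4),
$$|a_{r_{i+1}^2}-a_{r_i^2}|_s\le CR^s\,2^{i(s-\beta')}2^{-i\alpha/2}.$$
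If $s<\beta'$, then $a_t\to0$ on $\mathcal Q_s$, and we sum over $i\ge k$. If $s\ge\beta'$, we sum over $i<k$ and use the bound on $a_{R^2}$. In both cases,
$$r_k^{-s}|a_{r_k^2}|_s\le C2^{-k\beta'}.$$
By (4.1), the same bound holds for $r_k^{-s}|M(P_{r_k^2}f)|_s$.

*Step 2. Improvement of the norm.* Apply Proposition 2.1 to $P_{r_k^2}f$ with $\varepsilon=2^{-\sigma-1}$. Whenever $r_k\ge m$, it gives
$$N(r_{k+1})\le2^{-\sigma-1}N(r_k)+C2^{-k\beta'}.$$
The condition $r_k\ge m$ fails for a bounded number of indices, and for these we use $\mathcal S(0)$. Iterating the inequality proves $\mathcal S(\beta')$.

Finitely many applications of (4.5) give $\mathcal S(\sigma)$, and hence (4.2). Inserting (4.2) in (4.4) and summing over dyadic scales gives (4.3). ∎

### 4.3. Proof of Theorem 1.1

Let $f$ be centered and local. Its *order* $\sigma$ is the supremum of the numbers $\sigma'$ such that $f$ has order at least $\sigma'$. If $\sigma=\infty$, then (4.2) and (2.2) give decay faster than every power.

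*Step 1. Exact asymptotics.* Suppose $\sigma<\infty$. Then $f$ has order at least $\sigma$. The set of $s$ with $\mathcal Q_s\ne\{0\}$ is discrete, so maximality of $\sigma$ implies that $a_\infty\ne0$ on $\mathcal Q_\sigma$. We have
$$r^{\sigma-s}a_{r^2}(w)\longrightarrow\begin{cases}a_\infty(w)&\text{if }w\in\mathcal Q_s,\ s=\sigma,\\0&\text{if }w\in\mathcal Q_s,\ s\ne\sigma.\end{cases} \tag{4.6}$$
For $s\le\sigma$, this follows from (4.3). For $s>\sigma$, (4.2) and (4.4) give
$$|a_{r^2}|_s\le C+C\sum_{1\le2^i\le r}2^{i(s-\sigma-\alpha)}=o(r^{s-\sigma}).$$

Use (4.2) at scale $r/2$, followed by (2.3). This shows that $r^\sigma P_{r^2}f$ has a representative $g_r$ with
$$\|g_r\|_r+r\,\mathcal D(g_r)^{1/2}\le C.$$
By (4.1) and (4.6), all the normalized moments $r^{-s}M_w(g_r)$ converge. On $\mathcal Q_\sigma$ their limit is $a_\infty\ne0$. Lemma 2.3 now shows that $V_r(g_r)$ has a positive limit.

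In the two settings, $V_r(g_r)$ equals respectively
$$r^{2\sigma}\langle f,P_{2r^2}f\rangle\quad\text{and}\quad r^{2\sigma-d}\langle\!\langle f,P_{2r^2}f\rangle\!\rangle.$$
This proves the dichotomy, and shows that the exponent is the order of $f$.

*Step 2. Multiplicities.* Fix $\sigma\ge0$. By Step 1, the set in the statement is the space $Z$ of centered local functions of order greater than $\sigma$. It is obtained by imposing, in increasing order of $s\le\sigma$, the linear conditions $a_\infty|_{\mathcal Q_s}=0$. Its codimension is therefore at most $\sum_{s\le\sigma}\dim\mathcal Q_s$.

For the reverse inequality, let $v\in\bigoplus_{s\le\sigma}\mathcal Q_s$, and let $v_n$ be its part in $n$ variables. Define a local function $f_v$ by
$$\hat f_v(A):=R^{-nd/2}v_n(A/R)\,\mathbf 1_{\{A\subseteq B_R\}},\qquad n=\#A\ge1.$$
Then $\|f_v\|_R\le C|v|$. Pair $f_v$ with the homogeneous components of $v$ and use convergence of Riemann sums. For large $R$ this gives
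$$C|v|\sum_{s\le\sigma}R^{-s}|M(f_v)|_s\ge\sum_nR^{-nd}\sum_{A\subseteq B_R,\ \#A=n}v_n(A/R)^2\ge c|v|^2.$$
If $f_v\in Z$, then (4.3) bounds the left side by $CR^{-\alpha}|v|^2$. For large $R$ this forces $v=0$. The map $v\mapsto f_v$ is thus injective modulo $Z$, which completes the proof. ∎

## 5. The tail of the Green–Kubo integrand

In this section we use the extensive setting and assume $c\in\mathcal C_\kappa$. Put $\sigma_0:=3d/2+3$. Let $\check f$ be the image of $f$ under inversion. We call a centered local function $f$ *odd* if $f+\check f$ is a gradient. The current is odd, since $\check j_i=-\tau_{-e_i}j_i$.

### 5.1. Parity

**Lemma 5.1.** *Every odd function has order at least $\sigma_0$.*

*Proof.* Inversion commutes with $P_t$. The operator $\bar\Delta$ preserves parity and translation invariance. Hence $a_t(w)=0$ for every translation-invariant $w$ of even degree.

Now let $w\in\mathcal P_{n,k}$ be nonzero and translation invariant, with $k$ odd. For $n=1$, such a polynomial would be constant. For $n=2$, it would be a function of $x_1-x_2$, which is even by symmetry. Thus $n\ge3$. A symmetric linear polynomial has the form $\xi\cdot\sum_ix_i$, and it is translation invariant only if $\xi=0$. Thus $k\ge3$, and $nd/2+k\ge\sigma_0$. ∎

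Since $\sigma_0-d/2=d+3$, Lemma 5.1 and Step 1 of Section 4.3 show that the limit in Theorem 1.2(i) exists. It is a nonnegative quadratic form in $p$. It is positive exactly when the functional $a_\infty$ associated with $p\cdot j$ is nonzero on $\mathcal T_{\sigma_0}$. This proves part (i).

### 5.2. Analytic dependence on the rates

For three points with barycenter $\bar x$, set
$$w_i(x_1,x_2,x_3):=\sum_{m=1}^3\big((x_m-\bar x)\cdot e_i\big)^3\in\mathcal T_{\sigma_0}.$$
The polynomial $\bar\Delta w_i$ is symmetric, linear and translation invariant, so it vanishes. For odd $f$, we may therefore define
$$\mu_i(c,f):=a_\infty(w_i)=\lim_{t\to\infty}M_{w_i}(P_t^cf),$$
where the superscript records the rates.

**Lemma 5.2.** *For fixed odd $f$, the function $c\mapsto\mu_i(c,f)$ is continuous on $\mathcal C_\kappa$ and real analytic along every line.*

*Proof.* Allow complex rates near a compact subset of $\mathcal C_\kappa$. The forms $\mathcal E$ are sectorial, have a common domain, and depend linearly on $c$. Hence $P_t^c$ is holomorphic in $c$ [K, Chapters VII and IX]. By Lemma 2.2, the series defining
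$$m_k(c):=M_{w_i}(P^c_{4^k}f)$$
converges locally uniformly. Thus $m_k$ is holomorphic. Using (2.1) and Lemma 2.2 with $R=2^k$, we also get $|m_k|\le C2^{k\sigma_0}$.

For real rates, (4.3) gives $|m_{k+1}-m_k|\le C2^{-k\alpha}$, locally uniformly. This proves continuity.

Parametrize a compact segment in $\mathcal C_\kappa$ affinely by a real interval $I$. Let $\Omega$ be a thin complex neighborhood of $I$, and let $\varpi(z)$ be the harmonic measure of $I$ in $\Omega\setminus I$. The two-constants theorem gives
$$|m_{k+1}(z)-m_k(z)|\le C\,2^{-k\alpha\varpi(z)+k\sigma_0(1-\varpi(z))}.$$
The function $\varpi$ extends continuously to $I$ with value $1$. Hence $m_k$ converges uniformly in a complex neighborhood of $I$, and its limit is holomorphic there. ∎

### 5.3. Nonvanishing of the amplitude

**Lemma 5.3.** *For some $\kappa_0(d,\rho)$ there are rates $c^*\in\mathcal C_{\kappa_0}$, invariant under all lattice isometries, with $\mu_1(c^*,j_1)\ne0$.*

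*Proof.*

*Step 1. A test function.* Choose disjoint closed cubes $Q_1,Q_2,Q_3\subset\mathbb R^d$ such that $e_1\cdot\nabla_{x_1}w_1>0$ on their product. For example, take small cubes around $3e_1$, $0$ and $e_1$. Let $\zeta\ge0$ be smooth, nonzero and supported in the interior of $Q_1$. For large $R$, set
$$f:=\sum\zeta(x_1/R)(\psi_{x_1+e_1}-\psi_{x_1})\psi_{x_2}\psi_{x_3},$$
where the sum is over $x_m\in RQ_m\cap\mathbb Z^d$. Summation by parts in $x_1$ gives the first of the following bounds, and the choice of the cubes gives the second:
$$N_R(f)\le CR^{3d/2-1},\qquad M_{w_1}(f)\ge c_0R^{3d+2}, \tag{5.1}$$
with $c_0>0$. Up to a gradient, $f$ equals $\beta\,(\psi_{e_1}-\psi_0)$, where
$$\beta:=\sum\zeta(x_1/R)\psi_{x_2-x_1}\psi_{x_3-x_1}.$$
The function $\beta$ does not depend on $\eta_0$ or $\eta_{e_1}$.

Average $\beta$ over the lattice isometries that preserve the bond $\{0,e_1\}$. Call the result $\beta^*$, and set $f^*:=\beta^*(\psi_{e_1}-\psi_0)$. Each of these isometries preserves $N_R$ and multiplies $\psi_{e_1}-\psi_0$ and $w_1$ by the same sign. Hence $f^*$ satisfies (5.1). It is odd, because the isometries include $x\mapsto e_1-x$.

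*Step 2. Perturbation of simple exclusion.* Apply (4.3) with the rates $c\equiv1$. It gives
$$|\mu_1(1,f^*)-M_{w_1}(f^*)|\le CR^{\sigma_0-\alpha}N_R(f^*)\le CR^{3d+2-\alpha}.$$
Fix $R$ so large that $\mu_1(1,f^*)\ne0$.

Transport $\beta^*$ to all bonds by lattice isometries, and let $c^z:=1+z\beta^*$. For small real $z$, these are positive rates of a fixed finite range $\kappa_0$. Their current is
$$j_1=(\eta_0-\eta_{e_1})-z\sqrt\chi\,f^*,$$
and the first term is a gradient. Thus $\mu_1(c^z,j_1)=-z\sqrt\chi\,\mu_1(c^z,f^*)$. By Lemma 5.2, this is nonzero for small $z\ne0$. ∎

*Proof of Theorem 1.2(ii).* Let $\kappa\ge\kappa_0$ and define
$$\Theta(c):=\det\big(\mu_i(c,j_k)\big)_{i,k=1}^d.$$
The current is linear in $c$. By Lemma 5.2, $\Theta$ is therefore continuous on $\mathcal C_\kappa$ and analytic along lines.

At $c=c^*$, coordinate reflections show that the matrix is diagonal, and coordinate permutations show that its diagonal entries agree. Lemma 5.3 then gives $\Theta(c^*)\ne0$.

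Both cones in the statement are convex and contain $c^*$. In either cone, the zero set of $\Theta$ is relatively closed and meets each ray from $c^*$ in a countable set. Integration in polar coordinates shows that it is null.

Finally, suppose $\Theta(c)\ne0$ and $p\ne0$. Then $\mu_i(c,p\cdot j)\ne0$ for some $i$. By Section 5.1, $p\cdot\mathbf Ap>0$. ∎
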